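\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Symplectic line arrangements and the Pappus configuration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A combinatorial line arrangement has finitely many complex realizations up to isotopy. We show that this fails symplectically, and we find the exact number of lines at which it starts to fail. The Pappus arrangement of nine lines has infinitely many symplectic realizations in $\CP^2$, distinguished by the fundamental groups of their complements. In contrast, every symplectic arrangement of at most eight lines is isotopic to a complex one. We also construct infinitely many equisingular, pairwise non-isotopic, irreducible rational symplectic curves of degree nine.
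\end{abstract}

\section{Introduction}

In \cite{GS22,GS24}, Golla and Starkston study a singular symplectic curve through its resolution. After blowing up, the curve becomes a configuration of embedded surfaces. Homology classes then locate exceptional spheres, and blowing down in a different way leads, by a theorem of McDuff, to a simpler plane curve. In \cite{GS24} this is used to classify symplectic fillings. Here we apply the same point of view to the isotopy problem for line arrangements.

A \emph{symplectic line} is an embedded symplectic sphere in $(\CP^2,\omega_{\rm FS})$ in the class of a line. A \emph{symplectic line arrangement} is a finite labeled collection of symplectic lines which is modeled on complex lines near each intersection point. Its \emph{combinatorial type} records which lines pass through a common point, and a \emph{multiple point} is a point on at least three lines. All isotopies are equisingular symplectic isotopies, as in \cite{GS22}.

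The complex realizations of a combinatorial type form a quasi-projective variety, so they fall into finitely many isotopy classes. Ruberman and Starkston \cite{RS} began the comparison of this variety with the spaces of symplectic, smooth and topological realizations. They observed that the non-Pappus arrangement of nine lines is realized symplectically, although it has no complex realization. Starkston had shown that arrangements of at most six symplectic lines are isotopic to complex ones \cite[Lemma 3.4.5]{St}. Recently Sugawara \cite{Su} constructed infinitely many \emph{topological} realizations of a fixed type with pairwise non-homotopy equivalent complements. To our knowledge it has remained open whether a type can have infinitely many \emph{symplectic} realizations. It can.

\begin{theorem}\label{t:pappus}
The Pappus arrangement has infinitely many symplectic realizations whose complements have pairwise non-isomorphic fundamental groups. None of them is isotopic to a complex arrangement.
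\end{theorem}

For the proof, we view the Pappus arrangement as three triangles in a pencil of cubics, and degenerate it until three of its lines run parallel along an annulus. There we braid them. After blowing up the base points of the pencil and smoothing the nodes, the arrangement becomes a braided union of tori in a rational elliptic surface, whose complement is easy to understand.

The braiding operation is due to Fintushel and Stern \cite{FS}. Etg\"u and Park \cite{EP} used it to produce non-isotopic tori in multiples of the fiber class, including in the rational elliptic surface. The new point is that it can be applied to singular members of a pencil in a way that keeps every component of genus zero. This also gives irreducible examples.

\begin{theorem}\label{t:nonic}
There are infinitely many irreducible rational symplectic curves of degree $9$ in $\CP^2$, each with nine ordinary triple points and one node as its singularities, whose complements have pairwise non-isomorphic fundamental groups.
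\end{theorem}

Infinite families of equisingular symplectic plane curves go back to Moishezon \cite{Mo} (see also \cite{ADK}), but those curves have large genus. In genus zero, nodal curves are isotopic to complex curves by Barraud \cite{Bar}, and Orevkov found a curve of degree $8$ which is not \cite[Section 8]{GS22}. A related phenomenon is Baykur's discovery of planar contact manifolds with infinitely many Stein fillings \cite{Bay}. Those examples concern planar Lefschetz fibrations over a disk rather than closed curves in $\CP^2$.

Next we show that Theorem \ref{t:pappus} uses the smallest possible number of lines.

\begin{theorem}\label{t:eight}
Every symplectic arrangement of at most eight lines is isotopic to a complex arrangement. Each combinatorial type with at most eight lines has at most one symplectic isotopy class, except for the MacLane type, which has at most two.
\end{theorem}

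This is a symplectic counterpart of the theorem of Goodman and Pollack that eight real pseudolines can always be straightened \cite{GP}. The essential case is the MacLane arrangement, which cannot be built by repeatedly drawing a line through two points. Following the method of \cite{GS22,GS24}, we blow it up and then blow down to a nodal cubic with two inflection lines.

\begin{cor}\label{c:threshold}
There is a combinatorial type with $n$ lines and infinitely many symplectic isotopy classes if and only if $n\ge 9$.
\end{cor}

\subsubsection*{Organization}
In Section \ref{s:braid} we describe the braiding construction and compute a twisted cohomology group of the complement. In Section \ref{s:families} we prove Theorems \ref{t:pappus} and \ref{t:nonic}. Section \ref{s:background} recalls the results on symplectic curves needed in Section \ref{s:eight}, where we prove Theorem \ref{t:eight} and Corollary \ref{c:threshold}. Section \ref{s:questions} contains some questions.

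\section{Braiding three members of a pencil of cubics}\label{s:braid}

\subsection{The construction}
Fix a pencil of cubics $C_t=\{U+tV=0\}$ with nine distinct base points, and let $f=-U/V$. Blowing up the base points gives an elliptic fibration $f\colon Y\to\CP^1$ on a rational surface.

Let $D\subset\C$ be a closed disk centered at $0$. A \emph{braiding region} is an embedded copy
\[
R=S^1\times[0,1]\times D\subset \CP^2\setminus\{\text{base points}\}
\]
on which $f(\theta,s,t)=t$, and such that the annulus $A_t=S^1\times[0,1]\times\{t\}$ is non-separating in $C_t$ whenever $C_t$ is smooth. The regular values of $f$ in $D$ form a connected set, so it suffices to check the last condition for one smooth $C_t$.

Each $A_t$ is complex and $R$ is compact. Hence there is a constant $\kappa>0$ such that the surface $\{(\theta,s,b(s))\}$ is symplectic for every smooth path $b\colon[0,1]\to D$ with $|b'|\le\kappa$. We call $\kappa$ a \emph{slope bound} for $R$.

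Choose distinct points $t_1,t_2,t_3$ in the interior of $D$ such that each $C_{t_j}$ is reduced with at worst nodes. The curve $C=C_{t_1}\cup C_{t_2}\cup C_{t_3}$ has an ordinary triple point at each base point, and its other singularities are nodes. Represent a braid $\beta\in B_3$ by strands $b_1,b_2,b_3\colon[0,1]\to D$ which are constant near the ends and have endpoints in $\{t_1,t_2,t_3\}$. Set
\[
C_\beta=(C\setminus R)\ \cup\ \bigcup_{j=1}^3\{(\theta,s,b_j(s))\}.
\]
This curve agrees with $C$ outside $R$, so it has the same singular points. It has degree $9$ because $H_2(R)=0$.

\begin{lemma}\label{l:symp}
If $|t_j|\le\kappa/4$ for all $j$, then every $\beta\in B_3$ has a representative for which $C_\beta$ is symplectic.
\end{lemma}

\begin{proof}
On $[0,\frac13]$, move each $t_j$ radially to $\eta t_j$ with speed at most $4|t_j|$. On $[\frac13,\frac23]$, follow a fixed representative of $\beta$ multiplied by $\eta$. On $[\frac23,1]$, reverse the radial motion. For small $\eta>0$, all speeds are at most $\kappa$.
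\end{proof}

\subsection{The complement}
Write $\pi_\beta=\pi_1(\CP^2\setminus C_\beta)$. The group $B_3$ acts on the free group on $x_1,x_2,x_3$: the generator $\sigma_i$ sends $x_i\mapsto x_ix_{i+1}x_i^{-1}$ and $x_{i+1}\mapsto x_i$, and fixes the remaining generator. Define
\[
G_\beta=\langle x_1,x_2,x_3\mid x_1x_2x_3=1,\ \beta(x_j)=x_j \text{ for } j=1,2,3\rangle .
\]

\begin{prop}\label{p:group}
There is a surjection $\pi_\beta\to G_\beta$ which takes each positive meridian to a conjugate of some $x_j$. Its kernel is normally generated by the following elements:
\begin{itemize}
\item for each triple point, the product of the three local meridians;
\item for each node, the element $\mu_+\mu_-^{-1}$, where $\mu_\pm$ are the two local meridians.
\end{itemize}
Each of these elements commutes with a meridian.
\end{prop}

\begin{proof}
Let $T_\beta\subset Y$ be obtained from the proper transform of $C_\beta$ by smoothing all nodes.

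Passing from $\CP^2$ to $Y$ adds the exceptional curves to the complement, and so kills their meridians. The meridian of an exceptional curve is the product of the three local meridians at the triple point, and it is central in the local group. Smoothing a node replaces the local group $\Z\mu_+\oplus\Z\mu_-$ by its quotient by $\mu_+\mu_-^{-1}$. By van Kampen's theorem, $\pi_1(Y\setminus T_\beta)$ is the quotient of $\pi_\beta$ by the listed elements. It remains to identify this group with $G_\beta$.

Smoothing the nodes of a fiber yields a nearby regular fiber, up to a small isotopy. So $T_\beta$ is isotopic to the result of the braiding construction applied to three regular values $t_1',t_2',t_3'$. Let $D'\subset D$ be a small disk of regular values. Choose an isotopy of $D$ which carries the $t_j'$ into $D'$ through regular values, and apply it both to the three points and to the strands. This gives an isotopy of $T_\beta$. Then isotope the strands into $D'$, relative to their endpoints. Now $T_\beta\subset f^{-1}(D')$.

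Trivialize the torus bundle $f^{-1}(D')$ in a way that extends the product structure of $R$. Since the annuli $A_t$ are non-separating, we obtain
\[
(f^{-1}(D'),T_\beta)\cong S^1\times(S^1\times D',\hat\beta),
\]
where $\hat\beta$ is the closed braid. Therefore
\[
\pi_1(f^{-1}(D')\setminus T_\beta)=\langle a\rangle\times\langle x_1,x_2,x_3,b\mid bx_jb^{-1}=\beta(x_j)\rangle,
\]
and the fundamental group of the boundary $3$-torus is generated by $a$, $b$ and $x_1x_2x_3$.

Finally, $Y\setminus f^{-1}(\operatorname{int}D')$ is simply connected. Indeed, $Y$ is simply connected, and the meridian of a fiber bounds a disk in an exceptional section. Gluing in this piece kills $a$, $b$ and $x_1x_2x_3$, which leaves $G_\beta$.
\end{proof}

\subsection{Twisted cohomology}
By Proposition \ref{p:group}, there is a homomorphism $\chi\colon\pi_\beta\to\Z/3$ which sends every positive meridian to $1$. Let $K$ be a field of characteristic different from $2$ and $3$ that contains a primitive cube root of unity $\zeta$. Write $K_\chi$ for $K$ with $g$ acting by $\zeta^{\chi(g)}$. We will use the braids
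\[
\beta_k=(\sigma_1^3\sigma_2^3)^k,\qquad k\in\Z .
\]
The braid $\beta_k$ is pure if $3\mid k$, and otherwise it permutes the strands cyclically.

\begin{prop}\label{p:H1}
The dimension of $H^1(\pi_{\beta_k};K_\chi)$ is $1$ if $k=0$ in $K$, and $0$ otherwise.
\end{prop}

\begin{proof}
A cocycle $u$ is the same as an affine action $z\mapsto\zeta^{\chi(g)}z+u(g)$ on $K$, and coboundaries are the actions with a fixed point. Each normal generator in Proposition \ref{p:group} lies in $\ker\chi$, so it acts as a translation. This translation commutes with a non-trivial rotation, so it is trivial. Hence every such action factors through $G_{\beta_k}$.

Let $x_j$ act as the rotation $z\mapsto c_j+\zeta(z-c_j)$. The relation $x_1x_2x_3=1$ says that $c=(c_1,c_2,c_3)$ lies in the plane
\[
W=\{c\in K^3 : c_1+\zeta c_2+\zeta^2c_3=0\}.
\]
The coboundaries are the multiples of $\mathbf 1=(1,1,1)$. The remaining relations say that $c$ is fixed by $\beta_k$, where
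\[
\sigma_1(c)=(c_1+\zeta(c_2-c_1),\,c_1,\,c_3),\qquad
\sigma_2(c)=(c_1,\,c_2+\zeta(c_3-c_2),\,c_2).
\]
Both maps fix $\mathbf 1$. On the line $W\cap\{c_3=0\}$, the map $\sigma_1$ is multiplication by $-\zeta$. The same holds for $\sigma_2$ on $W\cap\{c_1=0\}$. Thus on $W$ we have
\[
\sigma_1^3(c)=2c_3\mathbf 1-c,\qquad \sigma_2^3(c)=2c_1\mathbf 1-c .
\]
It follows that $\beta_k(c)=c\pm2k(c_3-c_1)\mathbf 1$, where the sign depends only on the convention for composing braids. If $k=0$ in $K$, all of $W$ is fixed. Otherwise a fixed vector has $c_1=c_3$, and such a vector of $W$ is a multiple of $\mathbf 1$.
\end{proof}

\begin{lemma}\label{l:infinite}
Let $S$ be a set of non-zero integers such that infinitely many primes $p\equiv1\pmod 3$ divide an element of $S$. Then the groups $\pi_{\beta_k}$ with $k\in S$ fall into infinitely many isomorphism classes.
\end{lemma}

\begin{proof}
Let $\pi$ be a finitely presented group. Call a prime $p\equiv 1\pmod 3$ \emph{special} for $\pi$ if
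\[
\dim H^1(\pi;(\F_p)_\psi)>\dim H^1(\pi;\C_\psi)
\]
for some surjection $\psi\colon\pi\to\Z/3$ and some primitive cube root of unity in $\F_p$. The set of special primes depends only on the isomorphism class of $\pi$.

This set is finite. There are finitely many $\psi$. For each of them, the cocycles form the kernel of a Fox matrix with entries in $\Z[e^{2\pi i/3}]$, and the rank of this matrix drops modulo only finitely many prime ideals.

By Proposition \ref{p:H1}, every prime $p\equiv1\pmod3$ which divides $k\neq0$ is special for $\pi_{\beta_k}$. Finitely many isomorphism classes cannot account for infinitely many primes.
\end{proof}

\section{Infinite families in degree nine}\label{s:families}

We begin with the Pappus arrangement, where the task is to find a braiding region. Put
\[
P=x^2y+y^2z+z^2x,\qquad Q=xy^2+yz^2+zx^2,
\]
and consider the triangles
\[
\Delta_\lambda=(x+\lambda y)(y+\lambda z)(z+\lambda x)=(1+\lambda^3)xyz+\lambda P+\lambda^2Q .
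\]
For small $\varepsilon>0$, let $(\lambda_1,\lambda_2,\lambda_3)=(\varepsilon,-\varepsilon,\varepsilon^{-2})$, so that $\lambda_1\lambda_2\lambda_3=-1$. With
\[
U=xyz+\varepsilon^2Q,\qquad V=P+\varepsilon^2xyz,
\]
we have
\begin{equation}\label{e:pencil}
\Delta_{\lambda_1}=U+\varepsilon V,\qquad
\Delta_{\lambda_2}=U-\varepsilon V,\qquad
\varepsilon^6\Delta_{\lambda_3}=U+\varepsilon^4V .
\end{equation}

So the three triangles belong to one pencil. Its base points are the three coordinate points and the six points $(\lambda_i\lambda_j:-\lambda_j:1)$ with $i\ne j$. These nine points are distinct, so each lies on exactly one line of each triangle. Since $\lambda_j^3\ne-1$, each triangle has three nodes. The nine lines, with their nine triple points and nine double points, form the Pappus arrangement.

\begin{lemma}\label{l:region}
For small $\varepsilon>0$ this pencil has a braiding region whose disk $D$ and slope bound $\kappa$ do not depend on $\varepsilon$.
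\end{lemma}

\begin{proof}
Work in the chart $y=1$, near the annulus $\{x=0,\ 1\le|z|\le2\}$. The function $f_\varepsilon=-U/V$ is holomorphic there and depends smoothly on $\varepsilon$, including at $\varepsilon=0$, where
\[
f_0=-\frac{xz}{z+x^2+xz^2}.
\]
Along the annulus $f_0=0$ and $\partial f_0/\partial x=-1$. Hence, for a fixed small disk $D$ and all small $\varepsilon\ge0$, the coordinates $(z,f_\varepsilon)$ define embeddings of $\{1\le|z|\le2\}\times D$. These depend smoothly on $\varepsilon$, so they have a common slope bound. They avoid the base points because $V\neq0$ on their images.

For $t=\varepsilon$, the annulus $A_t$ lies in the line $x+\varepsilon y=0$. The two nodes of $\Delta_\varepsilon$ on this line are at $z=\varepsilon^2$ and $z=-1/\varepsilon$, on opposite sides of $A_t$. So $A_t$ is non-separating in the triangle, and hence in the nearby smooth cubics.
\end{proof}

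\begin{proof}[Proof of Theorem \ref{t:pappus}]
By \eqref{e:pencil}, the triangles are the members with $(t_1,t_2,t_3)=(\varepsilon,-\varepsilon,\varepsilon^4)$. Fix $\varepsilon$ so small that these points are interior to $D$ and $\varepsilon\le\kappa/4$. By Lemmas \ref{l:symp} and \ref{l:region}, we obtain symplectic curves $C_{\beta_k}$.

Suppose that $3\mid k$, so that $\beta_k$ is pure. Each of the three lines meeting $R$ is then replaced by an embedded symplectic sphere in the same homology class, passing through the same singular points. The other six lines are unchanged, and no new intersections appear. Thus $C_{\beta_k}$ is a symplectic realization of the Pappus arrangement. By Lemma \ref{l:infinite}, infinitely many groups $\pi_{\beta_k}$ occur among the non-zero multiples $k$ of $3$.

Papadima and Suciu \cite{PS} proved that, for complex line arrangements with only double and triple points, the characteristic polynomial of the monodromy on the first homology of the Milnor fiber is determined by the combinatorial type. In particular, so is $\dim H^1(\pi;\C_\chi)$, which is the multiplicity of $\zeta$ as an eigenvalue. By Proposition \ref{p:H1}, this dimension is $1$ for the complex arrangement $C_{\beta_0}$, and $0$ for $C_{\beta_k}$ when $k\ne0$. So the latter are not isotopic to complex arrangements.
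\end{proof}

\begin{remark}
The last step shows that the Papadima--Suciu theorem does not extend to symplectic line arrangements.
\end{remark}

\begin{proof}[Proof of Theorem \ref{t:nonic}]
Take a generic pencil of cubics, parametrized so that $C_0$ is an irreducible nodal cubic. Choose an annulus in the smooth part of $C_0$ which avoids the base points and, in the normalization, separates the two preimages of the node. The map $f$ is a submersion along this annulus, so the annulus thickens to a braiding region. Let $t_1=0$, and let $t_2,t_3$ be regular values small enough for Lemma \ref{l:symp}.

Removing the annuli $A_{t_j}$ from the normalization of $C$ leaves two disks, coming from $C_0$, and two annuli, coming from $C_{t_2}$ and $C_{t_3}$. If $3\nmid k$, the strands of $\beta_k$ join these four pieces into a single chain with a disk at each end. So the normalization of $C_{\beta_k}$ is a sphere. The singularities of $C_{\beta_k}$ are the nine triple points and the node of $C_0$. Now apply Lemma \ref{l:infinite} to the set of integers not divisible by $3$.
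\end{proof}

\section{Background on symplectic curves}\label{s:background}

We now recall what is needed for Theorem \ref{t:eight}. A \emph{configuration} is a singular symplectic curve with labeled components. Every configuration is $J$-holomorphic for some tame almost complex structure $J$, and the space of such $J$ is contractible. Isotopies correspond to families of $J_t$-holomorphic configurations with constant singularity types. See \cite[Sections 2 and 3]{GS22} for these foundations.

\begin{theorem}[McDuff \cite{Mc}]\label{t:mcduff}
A closed symplectic $4$-manifold with $b_2=1$ that contains an embedded symplectic sphere of square $+1$ is symplectomorphic to $\CP^2$ with a multiple of $\omega_{\rm FS}$. The symplectomorphism can be chosen to take the sphere to a line.
\end{theorem}

\begin{theorem}[Barraud \cite{Bar}]\label{t:barraud}
An irreducible rational symplectic curve in $\CP^2$ whose singularities are positive nodes is isotopic to a complex curve.
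\end{theorem}

\begin{prop}[{\cite[Proposition 5.1]{GS22}}]\label{p:addline}
Suppose a type of configuration in $\CP^2$ is obtained from a type $\mathcal C$ by adding a line that is transverse to every branch of $\mathcal C$ and contains at most two singular points of $\mathcal C$. Then forgetting the line is a bijection between the isotopy classes of the two types.
\end{prop}

\begin{theorem}[Ruberman--Starkston \cite{RS}]\label{t:fano}
The Fano arrangement has no symplectic realization.
\end{theorem}

A \emph{deformation} of a configuration in $(M,\omega)$ is a path of symplectic forms $\omega_t$ together with an equisingular family of $\omega_t$-symplectic configurations. We call a configuration \emph{algebraic} if it deforms to a complex curve in a rational surface with a K\"ahler form. The following is the birational invariance used in \cite[Section 4]{GS22}, in the form we need.

\begin{lemma}\label{l:birational}
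A configuration is algebraic if and only if its total transform under a blow-up at a singular point is algebraic. A configuration in $\CP^2$ is algebraic if and only if it is isotopic to a complex curve.
\end{lemma}

\begin{proof}
Symplectic blow-ups and blow-downs of configurations can be performed in one-parameter families. Up to deformation, they are independent of choices and inverse to each other \cite[Sections 3 and 4]{GS22}. For a complex curve they can be performed holomorphically, and the K\"ahler forms on a complex surface form a convex set. This gives the first statement.

For the second, a rational surface with $b_2=1$ is $\CP^2$, and we may assume that the deformation ends at a multiple of $\omega_{\rm FS}$. Rescale the forms so that they are cohomologous. Moser's argument then gives an isotopy to the image of a complex curve under a symplectomorphism of $\CP^2$. The symplectomorphism group of $\CP^2$ is connected \cite{Gr}.
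\end{proof}

\section{Arrangements of at most eight lines}\label{s:eight}

\subsection{Reduction to the MacLane arrangement}
The \emph{MacLane type} has eight lines and eight triple points. The triple points are indexed by $\F_3^2\setminus\{0\}$, and the lines by the affine lines of $\F_3^2$ that miss $0$. It is the unique $(8_3)$-configuration, just as the Fano type is the unique $(7_3)$-configuration \cite{Gru}. Its complex realizations form two orbits of $\mathrm{PGL}_3(\C)$; see \cite{NY}, where the inductive removal of lines used below is applied to complex realization spaces.

\begin{lemma}\label{l:comb}
Suppose a non-empty combinatorial type has at most eight lines, each containing at least three multiple points. Then it is the Fano type or the MacLane type.
\end{lemma}

\begin{proof}
Each line meets at most seven others. So it contains exactly three multiple points, with multiplicities $(3,3,3)$ or $(3,3,4)$.

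Suppose there is a quadruple point. Each of the four lines through it has two further triple points, and each of these points lies on two of the remaining lines. This gives eight distinct pairs among at most four lines, which is impossible. Hence the type is a $(7_3)$- or an $(8_3)$-configuration.
\end{proof}

\begin{prop}\label{p:generic}
Let $\mathcal A$ be a symplectically realizable type with at most eight lines, other than the MacLane type. Then $\mathcal A$ has exactly one isotopy class, and this class contains a complex arrangement.
\end{prop}

\begin{proof}
By Lemma \ref{l:comb} and Theorem \ref{t:fano}, some line $L$ of $\mathcal A$ contains $j\le2$ multiple points. The type $\mathcal A'=\mathcal A\setminus L$ is realizable and has at most seven lines. Uniqueness follows by induction from Proposition \ref{p:addline}. It remains to find a complex realization.

For a type $\mathcal B$ with $n$ lines, let $X(\mathcal B)$ be its variety of complex realizations. Put
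\[
e(\mathcal B)=2n-\sum_q(m_q-2),
\]
where $m_q$ runs over the multiplicities of the intersection points. Adding a line through exactly $i$ singular points changes $e$ by $2-i$.

We first claim that $\dim X(\mathcal B)\le e(\mathcal B)$ when $n\le8$. For the Fano type, $X(\mathcal B)$ is empty. For the MacLane type, both sides equal $8$. Otherwise Lemma \ref{l:comb} gives a line with $i\le2$ multiple points. Forgetting it defines a map with fibers of dimension at most $2-i$, and the claim follows by induction.

Now we show by induction that $X(\mathcal A)$ is non-empty of dimension $e(\mathcal A)$. Let $Z$ consist of the complex realizations of $\mathcal A'$ together with a new line through the $j$ prescribed singular points. If $j=2$, these two points lie on no common line of $\mathcal A'$, so the line joining them is indeed new. Hence $Z$ is non-empty and
\[
\dim Z=e(\mathcal A')+2-j=e(\mathcal A).
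\]
An element of $Z$ that is not of type $\mathcal A$ has its new line passing through more than $j$ singular points. Its type $\mathcal B$ therefore satisfies $e(\mathcal B)<e(\mathcal A)$. There are finitely many such types, so by the claim these elements form a set of dimension less than $\dim Z$.
\end{proof}

\subsection{A nodal cubic with two inflection lines}

\begin{lemma}\label{l:flex}
Suppose a configuration in $\CP^2$ consists of a rational cubic with one node and two distinct lines, each meeting the cubic at a single smooth point. Then it is isotopic to a complex configuration.
\end{lemma}

\begin{proof}
By Theorem \ref{t:barraud}, there is a path of tame structures $J_t$ and nodal $J_t$-holomorphic cubics $\Gamma_t$ with the following properties: $\Gamma_0$ is the given cubic, the two given lines are $J_0$-holomorphic, and $J_1$ is standard.

Let $\mathcal F$ be the set of triples $(t,p,\ell)$, where $p$ is a point of the normalization of $\Gamma_t$, and $\ell$ is a $J_t$-line with contact of order at least $3$ with the branch at $p$. By positivity of intersections, the order is exactly $3$, the point $p$ does not lie over the node, and $\ell$ meets $\Gamma_t$ nowhere else. We will show that $\mathcal F\to[0,1]$ is a finite covering.

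The $J_t$-lines form a compact $4$-manifold which varies smoothly with $t$ \cite{Gr,HLS}. Its tangent vectors at $\ell$ are the solutions of a real linear Cauchy--Riemann equation on the normal bundle of $\ell$. That bundle has degree $1$, so a non-zero tangent vector has exactly one zero, which is simple.

Choose local coordinates $(w,y)$, depending smoothly on $t$, in which the branch is $\{y=0\}$ and $J_t$ is standard along it. A line close to a tangent line is locally a graph $y=g(w)$. By the similarity principle, the lowest order Taylor term of $g$ at a zero $w_0$ is $\alpha(w-w_0)^m$, where $\alpha\neq0$ and $m$ is the local intersection number. So $\mathcal F$ is locally defined by the equations
\[
g(w_0)=\partial_wg(w_0)=\partial_w^2g(w_0)=0 .
\]
In particular $\mathcal F$ is closed, hence compact.

At a point of $\mathcal F$ we have $m=3$. Fix $t$, vary the line by $\xi$, and vary $w_0$ by $\delta$. The linearization of the equations is
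\[
(\xi,\delta)\longmapsto\bigl(\xi(w_0),\ \partial_w\xi(w_0),\ \partial_w^2\xi(w_0)+6\alpha\delta\bigr).
\]
If the first entry vanishes, the Cauchy--Riemann equation makes $d\xi(w_0)$ complex linear. If the second entry vanishes too, $\xi$ has a multiple zero, so $\xi=0$. The third entry then vanishes only for $\delta=0$. Thus the linearization is an injective map between real $6$-dimensional spaces, and $\mathcal F\to[0,1]$ is a finite covering.

The two given lines therefore extend to two disjoint sections of $\mathcal F$. For $(t,p,\ell)\in\mathcal F$, each of $p$ and $\ell$ determines the other. So the two lines remain distinct, and they meet away from $\Gamma_t$. This is the required isotopy.
\end{proof}

\subsection{The MacLane arrangement}

\begin{prop}\label{p:maclane}
Every symplectic realization of the MacLane type is isotopic to a complex one.
\end{prop}

\begin{proof}
Write $ij$ for $(i,j)\in\F_3^2$. The lines and their triple points are:
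\[
\begin{array}{llll}
a:\ 10,11,12\qquad & b:\ 01,11,21\qquad & c:\ 11,02,20\qquad & d:\ 10,21,02\\
a':\ 20,21,22 & b':\ 02,12,22 & c':\ 10,01,22 & d':\ 01,12,20 .
\end{array}
\]
The double points are $a\cap a'$, $b\cap b'$, $c\cap c'$ and $d\cap d'$. By Proposition \ref{p:addline}, after an isotopy we may add a line $N$ through $12$ and $21$ that meets $c$ and $c'$ in two new double points.

Blow up the eight triple points to obtain a manifold $X$ with exceptional spheres $E_p$. We keep the same names for proper transforms. The eight lines become $(-2)$-spheres, which we also denote by $S_1,\dots,S_8$, and they form four disjoint $A_2$ chains. The line $N$ becomes a $(-1)$-sphere, and
\begin{equation}\label{e:c1}
c_1(X)=[c]+[c']+[N].
\end{equation}
Let $\mathcal D$ be the configuration formed by $S_1,\dots,S_8$, $N$, $E_{11}$ and $E_{20}$.

\emph{Step 1: $\mathcal D$ is algebraic.} From the table, $\mathcal D$ contains three disjoint chains
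\[
(E_{11},b,b'),\qquad (E_{20},d',d),\qquad (N,c'),
\]
with self-intersections $(-1,-2,-2)$, $(-1,-2,-2)$ and $(-1,-2)$. The other components of $\mathcal D$ are $a$, $a'$ and $c$. The sphere $a$ meets the chains only in $E_{11}$, and $a'$ meets them only in $E_{20}$. The sphere $c$ meets each of $E_{11}$, $E_{20}$, $N$ and $c'$ once, and is disjoint from the other components.

Blow down each chain from left to right. The resulting manifold has $b_2=1$, and $a$ and $a'$ become $(+1)$-spheres meeting once. The curve $c$ acquires one node from the third chain, and a contact of order $3$ with each of $a$ and $a'$ from the first two. By Theorem \ref{t:mcduff}, the manifold is $\CP^2$ and we have the configuration of Lemma \ref{l:flex}. Since $\mathcal D$ is its total transform under a sequence of blow-ups at singular points, $\mathcal D$ is algebraic by Lemma \ref{l:birational}.

\emph{Step 2: the spheres $E_p$ persist.} Let $(\omega_t,\mathcal D_t)$ be a deformation ending at a complex curve. Choose tame structures $J_t$ for which $\mathcal D_t$ is holomorphic, so that all the spheres $E_p$ are $J_0$-holomorphic and $J_1$ is the final complex structure. We claim that each class $[E_p]$ is represented by an embedded $J_t$-holomorphic sphere for every $t$.

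The class $c_1$ takes the values $0,0,1$ on $c,c',N$. By \eqref{e:c1} and positivity of intersections, every irreducible $J_t$-curve $\Gamma$ has $c_1\cdot\Gamma\ge0$. Suppose that $c_1\cdot\Gamma=0$ and that $\Gamma$ is not one of the $S_i$. The $S_i$ span $c_1^\perp$ over $\mathbb Q$, so $[\Gamma]=\sum r_i[S_i]$. We have $\Gamma\cdot S_i\ge0$ for all $i$, and the inverse of the Cartan matrix of $A_2$ has positive entries. Hence all $r_i\le0$, which contradicts $\omega_t(\Gamma)>0$. So the $S_i$ are the only irreducible curves on which $c_1$ vanishes.

The class $[E_p]$ has non-zero Gromov--Witten invariant \cite{Mc}, so it has a stable $J_t$-holomorphic representative of genus zero. Since $c_1\cdot E_p=1$, this representative decomposes as
\[
[E_p]=[\Gamma]+Z,\qquad Z=\sum n_i[S_i],\quad n_i\ge0,
\]
where $\Gamma$ is a simple sphere with $c_1\cdot\Gamma=1$. If $Z\ne0$, then $Z^2\le-2$ and $E_p\cdot Z\ge0$, so
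\[
\Gamma^2=-1-2E_p\cdot Z+Z^2\le-3 .
\]
But the adjunction inequality gives $\Gamma^2\ge-1$. Therefore $Z=0$, and $\Gamma$ is embedded by adjunction. This proves the claim.

\emph{Step 3: blowing down.} The sphere in the class $[E_p]$ is unique by positivity of intersections, and it is regular by automatic transversality \cite{HLS}. So it varies smoothly with $t$. These eight spheres are pairwise disjoint. Each has total intersection number at most $1$ with each $A_2$ chain, so it meets the $S_i$ transversely and away from their double points.

Thus the total transform $\bigcup S_i\cup\bigcup E_p$ of the MacLane arrangement deforms equisingularly to a complex curve. The proposition follows from Lemma \ref{l:birational}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:eight}]
Combine Propositions \ref{p:generic} and \ref{p:maclane}. The complex MacLane arrangements form two orbits of a connected group, so they give at most two isotopy classes.
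\end{proof}

\begin{proof}[Proof of Corollary \ref{c:threshold}]
For $n\le8$ use Theorem \ref{t:eight}. For $n\ge9$, add $n-9$ generic lines to the Pappus type, and use Theorem \ref{t:pappus} and Proposition \ref{p:addline}.
\end{proof}

\section{Further questions}\label{s:questions}

The non-Pappus type is obtained from an arrangement of eight lines by adding a line through two singular points. By Proposition \ref{p:addline} and Theorem \ref{t:eight}, it has a single isotopy class. Imposing one more incidence gives the Pappus type, which has infinitely many.

\begin{question}
Which types with nine lines have infinitely many symplectic isotopy classes? Does every symplectic Pappus arrangement arise, up to isotopy and relabeling, from the construction of Section \ref{s:families} with some pure braid?
\end{question}

The curves of Theorem \ref{t:nonic} have concave neighborhoods, whose contact boundary depends only on the singularities, the genus and the self-intersection \cite[Theorem 2.13]{GS22}. In the notation of \cite{GS24}, their complements give infinitely many strong fillings of one contact manifold $(Y_C,\xi_C)$ with $C$ rational. However, the singularities of $C$ have several branches, and our construction does not produce cuspidal curves.

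\begin{question}
Does a rational cuspidal curve in $\CP^2$ with prescribed singularities have only finitely many symplectic isotopy classes?
\end{question}

\begin{thebibliography}{ADK03}

\bibitem[ADK03]{ADK} D. Auroux, S. K. Donaldson and L. Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. 326 (2003).

\bibitem[Bar99]{Bar} J.-F. Barraud, \emph{Nodal symplectic spheres in $\CP^2$ with positive self-intersection}, Int. Math. Res. Not. (1999).

\bibitem[Bay26]{Bay} R. \.I. Baykur, \emph{Planar contact 3-manifolds with infinitely many Stein fillings}, arXiv:2607.21303.

\bibitem[EP04]{EP} T. Etg\"u and B. D. Park, \emph{Non-isotopic symplectic tori in the same homology class}, Trans. Amer. Math. Soc. 356 (2004).

\bibitem[FS99]{FS} R. Fintushel and R. J. Stern, \emph{Symplectic surfaces in a fixed homology class}, J. Differential Geom. 52 (1999).

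\bibitem[GP80]{GP} J. E. Goodman and R. Pollack, \emph{Proof of Gr\"unbaum's conjecture on the stretchability of certain arrangements of pseudolines}, J. Combin. Theory Ser. A 29 (1980).

\bibitem[Gro85]{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem[Gr\"u09]{Gru} B. Gr\"unbaum, \emph{Configurations of points and lines}, Graduate Studies in Mathematics 103, Amer. Math. Soc., 2009.

\bibitem[GS22]{GS22} M. Golla and L. Starkston, \emph{The symplectic isotopy problem for rational cuspidal curves}, Compos. Math. 158 (2022); arXiv:1907.06787.

\bibitem[GS24]{GS24} M. Golla and L. Starkston, \emph{Rational cuspidal curves and symplectic fillings}, J. Symplectic Geom. 22 (2024); arXiv:2111.09700.

\bibitem[HLS97]{HLS} H. Hofer, V. Lizan and J.-C. Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. 7 (1997).

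\bibitem[McD90]{Mc} D. McDuff, \emph{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990).

\bibitem[Moi94]{Mo} B. Moishezon, \emph{The arithmetic of braids and a statement of Chisini}, Contemp. Math. 164 (1994).

\bibitem[NY12]{NY} S. Nazir and M. Yoshinaga, \emph{On the connectivity of the realization spaces of line arrangements}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 11 (2012).

\bibitem[PS17]{PS} \c{S}. Papadima and A. I. Suciu, \emph{The Milnor fibration of a hyperplane arrangement: from modular resonance to algebraic monodromy}, Proc. Lond. Math. Soc. 114 (2017).

\bibitem[RS19]{RS} D. Ruberman and L. Starkston, \emph{Topological realizations of line arrangements}, Int. Math. Res. Not. (2019); arXiv:1606.01776.

\bibitem[Sta15]{St} L. Starkston, \emph{Classifications and applications of symplectic fillings of Seifert fibered spaces over $S^2$}, Ph.D. thesis, University of Texas at Austin, 2015.

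\bibitem[Sug26]{Su} S. Sugawara, \emph{Topological line arrangements and their topological invariants}, arXiv:2607.23570.

\end{thebibliography}

\end{document}
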